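# Diagonalization in the bit complexity of matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any complex $n\times n$ matrix can be diagonalized, and reduced to Schur form, with $b\ge\log n$ bits of backward accuracy in
$$O(n^\alpha\, b\log b)+n^2b\log^{O(1)}(nb)$$
bit operations, by a randomized algorithm. Here $\alpha>2$ is any feasible exponent for matrix multiplication, so the first term is the cost of one product of $b$-bit matrices. The best previous bounds were about $n^\alpha b^6\log n$ and $n^3b^3$. We obtain spectral projectors by differentiating a finite iteration for the characteristic polynomial.

## 1. Introduction

Let $A\in\mathbb C^{n\times n}$ have spectral norm $\|A\|\le1$. Let $0<\delta<1$ and put $b=\lceil\log(8n/\delta)\rceil$, with logarithms to base 2. We study the number of bit operations needed to diagonalize $A$ with backward error $\delta$.

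Fix $\alpha\in(2,3]$ such that two $m\times m$ matrices of $p$-bit integers, with $p\ge\log(8m)$, can be multiplied in $O(m^\alpha p\log p)$ bit operations. One may take $\alpha=3$, or any $\alpha$ above the matrix multiplication exponent $\omega$. For the latter, apply a rational bilinear algorithm recursively with denominators cleared, and multiply integers as in [14].

### Previous results

| Source | Problem | Bit operations |
|---|---|---|
| Banks, Garza-Vargas, Kulkarni, Srivastava [2] | diagonalization | $O(n^\alpha b^6\log n\log b)$ |
| Colbrook [8] | Schur form | $O(n^3b^3\log b)$ |
| Pan, Chen [20] | eigenvalues only | $n^{\alpha+1}b$, up to logarithms |
| Shah [22], as tabulated in [23] | Hermitian diagonalization | $O(n^\alpha b^3\log b)$ |
| Sobczyk [23] | Hermitian eigenvalues only | $O(n^\alpha b\log b)+n^2b^{O(1)}$ |

Banks et al. [2, §6] asked whether the power of $\log(1/\delta)$ in their bounds can be reduced. Colbrook [8] recently reduced the working precision to $O(b)$ bits, using $O(n^3b^2)$ arithmetic operations. This solved Problem 3.3 of [1]. He also gave a deterministic near-cubic algorithm in unit-cost exact arithmetic [9].

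These results leave open whether the eigenproblem costs more bit operations than matrix multiplication, even for Hermitian matrices.

### New results

For a suitable absolute constant $c_0$, put
$$\mathcal T(n,b)=n^\alpha b\log b+n^2b\log^{c_0}(nb).$$
The first term dominates, up to a constant, whenever $\log b\le n^{(\alpha-2)/c_0}$.

**Theorem 1.** Let $n\ge2$. A randomized algorithm reads $O(b)$ bits of each entry of $A$ and uses $O(\mathcal T(n,b))$ bit operations. With probability at least $1-1/n$ it returns

1. an invertible $V$ and a diagonal $D$ with $\|A-VDV^{-1}\|\le\delta$ and $\|V\|\|V^{-1}\|\le50n^2/\delta$;
2. a matrix $Q$ and an upper triangular $T$ with $\|A-QTQ^*\|\le\delta$ and $\|Q^*Q-I\|\le\delta$.

We deduce this from a forward error result. From now on $b$ is a free integer parameter, except when we discuss Theorem 1 and Corollary 3. Call a matrix of order $n$ **$b$-separated** if $2^b\ge8n$, its $n$ eigenvalues $\lambda_j$ are pairwise at least $2^{-b}$ apart, and its spectral projectors satisfy $\|\Pi_j\|\le2^b$.

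**Theorem 2.** Let $A$ be $b$-separated with $\|A\|\le1$. With probability at least $1-2^{-b}$, every eigenvalue and a corresponding unit eigenvector can be computed to within $2^{-b}$, in $O(\mathcal T(n,b))$ bit operations in total.

**Corollary 3.** The time and probability bounds of Theorem 1 also hold for unitary diagonalization of a Hermitian matrix, the singular value decomposition of a square matrix, and the generalized Schur form of any square pencil. Here the inputs have norm at most 1, and the backward error and departure from unitarity are at most $\delta$.

The first term of $\mathcal T$ cannot be improved without improving matrix multiplication.

**Proposition 4.** For $2^b\ge8n$, multiplying two $n\times n$ matrices of $b$-bit integers reduces, in $O(n^2b\log b)$ bit operations, to one diagonalization of order $3n$ with backward error $2^{-O(b)}$.

Our algorithm uses variable precision, with longer numbers on smaller matrices. It is not a fixed-precision floating-point algorithm like those of [2, 8, 22], and we make no claim of practicality.

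### The method and its sources

Gawlik and Leok [12] identify the derivative of the polar decomposition with a block of a matrix sign function. They then compute it by differentiating an iteration step by step. We use their idea in the opposite direction and obtain the sign function as a derivative.

For a simple eigenvalue, $d\lambda_j(H)=\operatorname{tr}(\Pi_jH)$. Hence
$$\sum_jc_j\Pi_j=\Big(\nabla\sum_jc_j\lambda_j\Big)^{T}.\tag{1}$$
With $c_j=\operatorname{sign}\operatorname{Re}\lambda_j$, the left side is the matrix sign function. So differentiating an iteration for the eigenvalues gives the projector onto *any* chosen half of the spectrum. This removes both the Newton iteration for the sign and the search for a splitting line, each of which costs a factor $b$ in [2]. We differentiate in reverse order, as in Baur and Strassen [4].

The iteration we differentiate halves the order of a matrix polynomial and doubles its degree. Such reductions are known in algebraic complexity [13, 16, 18, 24]. We show that, after a random perturbation, the step at degree $d$ and its derivative need only $O(db)$ bits of accuracy. The matrices at that step have order $n/d$. The step therefore costs about $d^{2-\alpha}$ matrix products, and these costs have a bounded sum. Peng and Vempala [21] used a related trade between Krylov length and word length for sparse linear systems.

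The outer recursion is spectral divide and conquer [5], with the random range finder of [11].

## 2. Conventions and cited results

The norm $\|\cdot\|_F$ of a matrix polynomial is the Euclidean norm of all its coefficients. Computing $X$ *to $p$ bits* means finding a dyadic $\tilde X$ with $\|\tilde X-X\|_F\le2^{-p}$. Constants in exponents such as $2^{O(B)}$ are absolute. Constants in running times may depend on $\alpha$.

We count the cost of the integer arithmetic. Data movement fits in the second term of $\mathcal T$. A clock enforces the time bounds on unsuccessful runs.

We use the following rule throughout. Consider a fixed number of sums, products and truncations of matrix polynomials of dimensions $O(m)$, degree $O(k)$ and norm at most $2^B$, where $2^B\ge8mk$. The result is a $2^{O(B)}$-Lipschitz function of the inputs. By Kronecker substitution it can be computed to $p\ge B$ bits, from inputs known to $p+O(B)$ bits, at cost
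$$O(m^\alpha kp\log(kp)).\tag{2}$$

We cite four results.

**(F1)** (Pan [19].) Let $\chi$ be monic of degree $n$ with all roots in the unit disc, and let $B\ge n\log(2n)$. One can deterministically find $z_1,\dots,z_n$ with $\|\chi-\prod_i(z-z_i)\|_1\le2^{-B}\|\chi\|_1$ in $nB\log^{O(1)}(nB)$ bit operations. Here $\|\cdot\|_1$ is the $\ell^1$ norm of the coefficients.

**(F2)** (Banks, Kulkarni, Mukherjee, Srivastava [3].) Let $G$ have independent centered complex Gaussian entries of variance $1/n$. Let $\|A\|\le1$ and $0<\gamma<1$. For every open $U\subset\mathbb C$, the spectral projectors of $A+\gamma G$ satisfy
$$\mathbb E\sum_{\lambda_j\in U}\|\Pi_j\|^2\le\frac{n^2\operatorname{area}(U)}{\pi\gamma^2}.$$
Also $\Pr(\|G\|>2\sqrt2+t)\le2e^{-nt^2}$.

**(F3)** (Mahler [17].) Let $\sum_\beta a_\beta w^\beta$ have degree at most $q$ in each variable. Let $u$ be the mean of the natural logarithm of its modulus on the unit torus. Then $|a_\beta|\le e^u\prod_j\binom q{\beta_j}$.

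**(F4)** (Brent [7], with [14].) Division and square roots at precision $p$ cost $O(p\log p)$. Logarithms, sines and cosines cost $p\log^{O(1)}p$.

## 3. Tools

### Perturbation

The first lemma says that a random point is far from a given hypersurface. Estimates of this kind are classical [10]. We include a short proof.

**Lemma 5.** Let $f\ne0$ be a polynomial on $\mathbb C^\nu$ of degree at most $q$, where $q\ge1$. Let $x$ have independent coordinates with planar densities at most $\gamma^{-2}$, and let $0<\theta<1$. With probability at least $1-\theta$, $f$ has no zero within Euclidean distance $\gamma\sqrt\theta/(6\nu q^{3/2})$ of $x$.

*Proof.* Put $\rho=\gamma\sqrt\theta/(2\sqrt{\nu q})$ and $u(x)=\mathbb E_w\ln|f(x+\rho w)|$, with $w$ uniform on the unit torus. Write $u(x)-\ln|f(x)|$ as a telescoping sum whose $j$th term introduces $w_j$.

In that term, fix all variables except $x_j$ and $w_j$. Almost surely $f$ becomes a nonzero polynomial in its $j$th argument. It has at most $q$ roots $\xi$, and they do not depend on $x_j$. By Jensen's formula, the mean of the term over $w_j$ is $\sum_\xi\ln^+(\rho/|x_j-\xi|)$. This is nonnegative, and its expectation is at most $q\pi\rho^2/(2\gamma^2)$.

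Thus $u(x)-\ln|f(x)|$ is nonnegative with mean at most $\pi\theta/8$. By Markov's inequality, $e^{u(x)}\le2|f(x)|$ with probability at least $1-\theta$. On this event, (F3) gives, for $\|h\|\le\rho/(3q\sqrt\nu)$,
$$|f(x+h)-f(x)|\le e^{u(x)}\big(e^{q\|h\|_1/\rho}-1\big)\le2(e^{1/3}-1)|f(x)|<|f(x)|.\qquad\square$$

Changing one diagonal entry of a Schur form shows that
$$\min_{i\ne j}|\lambda_i(N)-\lambda_j(N)|\ \ge\ \operatorname{dist}(N,\{\text{matrices with a multiple eigenvalue}\}).\tag{3}$$

**Lemma 6.** Let $A$ be $b$-separated with $\|A\|\le2$, and let $\eta=\|A'-A\|\le2^{-4b}$. Then $A'$ has simple spectrum. Its eigenvalues, spectral projectors and unit eigenvectors lie within $2^{6b}\eta$ of corresponding ones of $A$.

*Proof.* On the circle of radius $2^{-b}/3$ about $\lambda_j$ we have $\|(z-A)^{-1}\|\le3n2^{2b}\le2^{3b}$. By a Neumann series, the resolvents of $A$ and $A'$ differ there by at most $2^{6b+1}\eta$. Integration gives $\|\Pi_j'-\Pi_j\|\le2^{5b}\eta<1$, so $\Pi_j'$ has rank one.

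The eigenvalue bound follows from
$$\lambda_j'-\lambda_j=\operatorname{tr}((A'-A)\Pi_j')+\operatorname{tr}(A(\Pi_j'-\Pi_j)).$$
If $y=\Pi_j'y$ is a unit vector, then $\Pi_jy/\|\Pi_jy\|$ is within $2^{5b+1}\eta$ of $y$. $\square$

### Positive definite systems

Recursive inversion loses precision at every level [11]. We supply the extra bits only at the deeper levels, where they are cheap.

**Lemma 7.** Let $G$ be Hermitian of order $n$ with spectrum in $[2^{-B},2^B]$, and let $p\ge B\ge\log(8n)$. Let $R$ be the upper triangular matrix with positive diagonal such that $R^*GR=I$. Then $R$ is a $2^{O(B)}$-Lipschitz function of $G$, and it can be computed to $p$ bits at cost $O(n^\alpha p\log p)$.

Consequently the same bounds hold for $G^{-1}=RR^*$, and for the orthonormal QR factor $XR$ of a square or tall matrix $X$ with at most $n$ rows and singular values in $[2^{-B},2^B]$.

*Proof.* Differentiating $R^*GR=I$ gives $Y+Y^*=-R^*\dot GR$, where $Y=R^{-1}\dot R$ is upper triangular with real diagonal. Hence $\|Y\|_F\le\|R^*\dot GR\|_F$. The set of admissible $G$ is convex, so the Lipschitz bound follows.

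Split $G$ into halves. Let $R_1$ be the factor for $G_{11}$, and $R_2$ the factor for the Schur complement $G_{22}-G_{21}R_1R_1^*G_{12}$. Then
$$R=\begin{pmatrix}R_1&-R_1R_1^*G_{12}R_2\\0&R_2\end{pmatrix}.$$
Both smaller matrices inherit the spectral bounds of $G$.

Require $p+cjB$ bits from the calls at depth $j$, and keep rounded matrices Hermitian. For a large constant $c$, each computed Schur complement is within $2^{-3B}$ of the exact one. The depth is at most $B$, so all spectra stay in $[2^{-B-1},2^{B+1}]$. Each call loses $O(B)$ bits relative to its two subcalls, so the requirements are met. The cost is
$$\sum_j2^j\,O\big((n2^{-j})^\alpha(j+1)^2p\log p\big)=O(n^\alpha p\log p).\qquad\square$$

The next lemma is a finite-precision form of the Morf–Bitmead–Anderson recursion [6]. It avoids generator compression, in the spirit of [15]. See [21] for a related solver.

**Lemma 8.** Let $k$ be a power of two, $\ell=\log(2k)$, and $p\ge B\ge\log(8mk)$. Let $H$ be Hermitian block Toeplitz, with $k\times k$ blocks of order $m$ and spectrum in $[2^{-B},2^B]$. Let $X$ have $O(m)$ columns and norm at most $2^B$. Then $H^{-1}X$ can be computed to $p$ bits at cost $O(m^\alpha k\ell^4p\log p)$.

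*Proof.* Let $Z$ be the block down-shift, and put $\Lambda=(I-Z)^{-1}-\frac12I$ and $J=\left(\begin{smallmatrix}0&I_m\\I_m&0\end{smallmatrix}\right)$. For every $G$,
$$(I-Z)(\Lambda G+G\Lambda^*)(I-Z)^*=G-ZGZ^*.$$
So for $W\in\mathbb C^{km\times2m}$, the Lyapunov equation $\Lambda G+G\Lambda^*=WJW^*$ has the unique solution
$$\mathcal G(W)=\sum_{j<k}Z^jUJU^*(Z^*)^j,\qquad U=(I-Z)W.$$
The matrix $[U,ZU,\dots,Z^{k-1}U]$ is block Toeplitz. Hence applying $\mathcal G(W)$, or a submatrix of it, to $O(m)$ columns takes two polynomial matrix products.

If $G=\mathcal G(W)$ is invertible and $Y=G^{-1}W$, then $\Lambda^*G^{-1}+G^{-1}\Lambda=YJY^*$. So once $Y$ is known, $G^{-1}$ can be applied in the same way, with $Z^*$ in place of $Z$.

The matrix $H-ZHZ^*$ vanishes outside its first block row and column. Therefore $H=\mathcal G((I-Z)^{-1}[E,F])$, where $E$ is the first block column of $I$, and $F$ is that of $H$ with its top block halved. It remains to compute $Y$ from $W$.

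*Recursion.* Split $G=\mathcal G(W)$ and $W$ into halves. The matrix $\Lambda$ is block lower triangular, and both of its diagonal blocks equal the half-size $\Lambda$. Thus $G_{11}=\mathcal G(W_1)$.

Let $G'$ be the Schur complement and let $L=[-G_{21}G_{11}^{-1},\,I]$, so that $LG=[0,G']$. Multiplying the Lyapunov equation by $L$ and $L^*$ gives $G'=\mathcal G(LW)$. We therefore compute
$$Y_1=\mathcal G(W_1)^{-1}W_1,\qquad W'=W_2-G_{21}Y_1,\qquad Y_2=\mathcal G(W')^{-1}W',$$
$$Y=\begin{pmatrix}Y_1-G_{11}^{-1}G_{12}Y_2\\Y_2\end{pmatrix}.$$
This takes two recursive calls and $O(1)$ polynomial products, with $G_{11}^{-1}$ applied through $Y_1$. For a single block, use Lemma 7.

*Precision.* Suppose inductively that all spectra lie in $[2^{-B-1},2^{B+1}]$. Then $\|L\|\le2^{O(B)}$, so every generator has norm at most $2^{O(B\ell)}$. On such generators, both $\mathcal G(W)$ and $\mathcal G(W)^{-1}W$ are $2^{O(B\ell)}$-Lipschitz in $W$. Each call therefore loses $O(B\ell)$ bits relative to its subcalls.

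Require $p+c(j+1)B\ell$ bits at depth $j$, with $c$ large. Then the computed $W'$ generates a Hermitian matrix within $2^{-3B}$ of $G'$. The depth is at most $B$, so the spectral bounds persist.

All numbers have $O(p\ell^2)$ bits. By (2), each of the $\ell$ levels costs $O(m^\alpha k\ell^3p\log p)$. $\square$

## 4. The doubling iteration and its derivative

In this section $n\ge2$ is a power of two, and $d$ ranges over $1,2,4,\dots,n$. Put $m=n/d$. Let $E_d$ consist of the first $m$ columns of $I_n$, and define
$$K_d(N)=[E_d,\,NE_d,\,\dots,\,N^{d-1}E_d].$$
Let $\Xi$ be the zero set of
$$\operatorname{disc}_z\big(\det(z-N)\big)\prod_d\det K_d(N).\tag{4}$$
This polynomial has degree at most $2n^2$. It is nonzero, because $K_d(N)=I$ when $N$ is the block down-shift with blocks of order $m$.

**Proposition 9.** Let $2^b\ge8n$ and $r=2^{-b}$. Suppose $M$ has $O(b)$-bit dyadic entries, $\|M\|\le\frac12$, and $\operatorname{dist}(M,\Xi)\ge2r$ in the spectral norm. A deterministic algorithm computes every $\lambda_j(M)$ to within $r/4$. For any $c_j\in\{0,\pm1\}$ chosen afterwards, it computes $\sum_jc_j\Pi_j(M)$ to within $r$. The total cost is $O(\mathcal T(n,b))$.

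The proof occupies the rest of this section. Let $\mathcal B=\{N:\|N-M\|<r\}$. Every $N\in\mathcal B$ satisfies $\|N\|\le\frac34$ and $\operatorname{dist}(N,\Xi)\ge r$.

The eigenvalues are simple on the convex set $\mathcal B$, so they can be labelled holomorphically there. Thus $\varphi=\sum_jc_j\lambda_j$ is holomorphic on $\mathcal B$, and $|\varphi|\le n$.

### 4.1 Block companion forms

**Lemma 10.** For $N\in\mathcal B$ we have $\|K_d(N)\|\le2$ and $\|K_d(N)^{-1}\|\le(3/r)^{d-1}\le\frac12r^{-2d}$.

*Proof.* The first bound follows from $\sum_j(3/4)^{2j}\le4$.

Orthonormalize the columns of $K=K_d(N)$ to get a unitary $Q=[Q_1,\dots,Q_d]$ with $Q_1=E_d$. Then $H=Q^*NQ$ is block upper Hessenberg.

We claim that $\sigma_{\min}(H_{j+1,j})\ge r$. Otherwise a change of norm less than $r$ in that block makes it singular. Call the result $H'$, and put $N'=QH'Q^*$. Then $Q^*K_d(N')$ is block upper triangular with the singular diagonal block $H'_{j+1,j}\cdots H'_{21}$. So $N'\in\Xi$, a contradiction.

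Write $Q_j=KY_j$. Then $Y_1=E_d$, and $Y_j$ is supported in its first $j$ blocks. For $j<d$ we have $NKY_j=KZY_j$, where $Z$ is the block down-shift. Hence
$$Y_{j+1}=\Big(ZY_j-\sum_{i\le j}Y_iH_{ij}\Big)H_{j+1,j}^{-1}.$$
With $y_j=\|[Y_1,\dots,Y_j]\|$, this gives $y_{j+1}\le(1+2/r)y_j\le(3/r)y_j$. Finally, $y_1=1$ and $y_d=\|K^{-1}\|$. $\square$

Let $\mathcal P_d$ be the affine space of monic $m\times m$ polynomials $P=z^dI+\sum_{j<d}P_jz^j$. Let $\operatorname{Comp}(P)$ be the block companion matrix, with identity blocks on the subdiagonal and last block column $-(P_0;\dots;P_{d-1})$. Its characteristic polynomial is $\det P$. Moreover,
$$[I,zI,\dots,z^{d-1}I]\,(z-\operatorname{Comp}(P))=[0,\dots,0,P(z)],$$
so $P(z)^{-1}$ is the bottom left block of $(z-\operatorname{Comp}(P))^{-1}$.

For $N\in\mathcal B$, let $\Gamma_d(N)$ be the unique $P\in\mathcal P_d$ with
$$\sum_{j=0}^dN^jE_dP_j=0,\qquad P_d=I.\tag{5}$$
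Equivalently, $K^{-1}NK=\operatorname{Comp}(P)$ with $K=K_d(N)$. In particular,
$$\Gamma_1(N)=z-N,\qquad\Gamma_n(N)=\det(z-N),\qquad\|\Gamma_d(N)\|_F\le2^{O(db)}.$$

To turn errors in $P$ into errors in $N$, define the affine map
$$L_{d,N}(P)=K\operatorname{Comp}(P)K^{-1}.$$
It is used only in the analysis. Since $KE_d=E_d$ and $K_d(\operatorname{Comp}(P))=I$, we have $K_d(L_{d,N}(P))=K$. Therefore $\Gamma_d(L_{d,N}(P))=P$ whenever $L_{d,N}(P)\in\mathcal B$. Also
$$L_{d,N}(\Gamma_d(N))=N,\qquad\|L_{d,N}(P)-L_{d,N}(P')\|\le r^{-2d}\|P-P'\|_F.\tag{6}$$

### 4.2 One step

Let $d<n$ and $s=m/2$. Write $P^\uparrow$ and $P^\downarrow$ for the top and bottom $s$ rows of $P\in\mathcal P_d$. Consider the linear map
$$S:\mathbb C^m[z]_{<d}\to\mathbb C^s[z]_{<2d},\qquad St=P^\downarrow t.$$
Both spaces have dimension $n$. We apply $S$ to matrices column by column. When $S$ is invertible, define
$$\Theta=z^d\binom{I_s}{0}-S^{-1}\left(z^dP^\downarrow\binom{I_s}{0}\right),\qquad\Phi_d(P)=P^\uparrow\Theta.\tag{7}$$
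The argument of $S^{-1}$ has degree less than $2d$, because $P$ is monic. By construction, $P^\downarrow\Theta=0$ and $\Phi_d(P)\in\mathcal P_{2d}$.

Gradients and transposes refer to the bilinear pairing $\langle X,Y\rangle=\sum_j\operatorname{tr}(X_j^TY_j)$.

**Lemma 11.** Let $P=\Gamma_d(N)$ with $N\in\mathcal B$.

1. $S$ is invertible, $\|S^{-1}\|\le8r^{-6d}$, and $\Phi_d(P)=\Gamma_{2d}(N)$.
2. The derivative $\mathcal J$ of $\Phi_d$ at $P$ has norm at most $2^{O(db)}$.
3. If $\|g\|_F\le2^{O(db)}$, then $\Phi_d(P)$ and $\mathcal J^Tg$ can be computed to $O(db)$ bits at cost
$$O\big(d^{2-\alpha}\log^5(2d)\cdot n^\alpha b\log b\big).\tag{8}$$

*Proof.* (1) By (5), every vector polynomial $v=Pt$ satisfies
$$\sum_jN^jE_dv_j=0.\tag{9}$$
Let $\deg t<d$, and write $E_d=[E_{2d},E']$. In terms of coefficient vectors, (9) says
$$K_{2d}(N)\,v^\uparrow+[E',NE',\dots,N^{2d-1}E']\,v^\downarrow=0.$$
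The second matrix has norm at most 2. So Lemma 10 gives $\|v^\uparrow\|_F\le r^{-4d}\|v^\downarrow\|_F$.

For $|z|=1$ we have $\|(z-N)^{-1}\|\le4$, and hence $\|P(z)^{-1}\|\le4r^{-2d}$. By Parseval's identity,
$$\|t\|_F\le4r^{-2d}\|v\|_F\le8r^{-6d}\|v^\downarrow\|_F=8r^{-6d}\|St\|_F.$$
This proves the bound on $S^{-1}$.

Now apply (9) to the columns of $P\Theta=\binom{\Phi_d(P)}0$. The result is equation (5) at degree $2d$. So $\Phi_d(P)=\Gamma_{2d}(N)$.

(2) Differentiate $P^\downarrow\Theta=0$ in a direction $\Delta$ of degree less than $d$. This gives $\dot\Theta=-S^{-1}(\Delta^\downarrow\Theta)$. Hence
$$\mathcal J\Delta=\Delta^\uparrow\Theta-P^\uparrow S^{-1}(\Delta^\downarrow\Theta).$$
The norms of $P$, $S^{-1}$ and $\Theta$ are all at most $2^{O(db)}$.

(3) Put $X^\sharp(z)=X(1/z)^T$, and let $[\cdot]_d$ keep the coefficients of $z^0,\dots,z^{d-1}$. We have $\langle g,XY\rangle=\langle X^\sharp g,Y\rangle=\langle gY^\sharp,X\rangle$. Therefore
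$$\mathcal J^Tg=\begin{pmatrix}[g\Theta^\sharp]_d\\-[h\Theta^\sharp]_d\end{pmatrix},\qquad h=S^{-T}\big[(P^\uparrow)^\sharp g\big]_d.\tag{10}$$

The map $S$ is a convolution without truncation. So $H=S^*S$ is block Toeplitz, with $d\times d$ blocks of order $m$. Its blocks come from one polynomial product, and its spectrum lies in $[2^{-O(db)},2^{O(db)}]$. Also $S^{-1}=H^{-1}S^*$ and $S^{-T}=\overline{SH^{-1}}$.

Thus (7) and (10) need $O(1)$ polynomial products and $O(1)$ uses of Lemma 8, with $k=d$ and $p,B=O(db)$. The cost is
$$O\big((n/d)^\alpha\,d\log^4(2d)\cdot db\log(db)\big),$$
which is bounded by (8). $\square$

Since $\alpha>2$, the sum of (8) over $d=1,2,4,\dots$ is $O(n^\alpha b\log b)$.

### 4.3 Proof of Proposition 9

Put $\varepsilon_d=r^{Cd}$, where the constant $C\ge8$ is fixed below.

**Forward pass.** Set $P^{(1)}=z-M$. For $d=1,2,\dots,n/2$, compute $P^{(2d)}\in\mathcal P_{2d}$ with
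$$\|P^{(2d)}-\Phi_d(P^{(d)})\|_F\le\varepsilon_d.$$

We show by induction that $P^{(d)}=\Gamma_d(N_d)$ for some $N_d\in\mathcal B$, so that Lemma 11 applies at every step. Put $N_1=M$ and $L_1=L_{1,M}$. Given $N_d$, put
$$L_{2d}=L_{2d,N_d},\qquad N_{2d}=L_{2d}(P^{(2d)}).$$
By Lemma 11 and (6), $L_{2d}(\Phi_d(P^{(d)}))=N_d$. Hence $\|N_{2d}-N_d\|\le r^{(C-4)d}$. Summing these bounds gives
$$\|N_{2d}-M\|\le2r^{C-4}\le r/4.\tag{11}$$
So $N_{2d}\in\mathcal B$ and $\Gamma_{2d}(N_{2d})=P^{(2d)}$, as required.

**Eigenvalues.** The scalar polynomial $\chi=P^{(n)}$ has the roots $\mu_j=\lambda_j(N_n)$. They lie in the unit disc, and by (3) they are at least $r$ apart. The Schwarz lemma on $\mathcal B$ and (11) give
$$|\mu_j-\lambda_j(M)|\le4r^{C-5}\le r/8.$$

Apply (F1) with $2^{n-B}<(r/4)^n$. Since $\|\chi\|_1\le2^n$, we have $\prod_i|\mu_j-z_i|\le2^{n-B}$. So each $\mu_j$ has some $z_i$ within distance $r/4$, and by separation this matching is a bijection. All other $z_i$ are at least $r/2$ from $\mu_j$. The matched error is therefore at most $2^{n-B}(2/r)^{n-1}$.

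Thus we can compute the $\mu_j$ to $O(nb\log^2n)$ bits at cost $n^2b\log^{O(1)}(nb)$. In particular, this proves the first assertion.

**The gradients.** Put $\varphi_d=\varphi\circ L_d$ and $g_d=\nabla\varphi_d(P^{(d)})$. Since $L_1(z+P_0)=-P_0$, identity (1) gives
$$g_1=-\Big(\sum_jc_j\Pi_j(M)\Big)^T.$$
We compute $g_n$ first and work back to $g_1$.

By (6) and (11), $\varphi_d$ is holomorphic and bounded by $n$ on the ball of radius $\rho_d=r^{2d+2}$ about $P^{(d)}$. On the ball of half that radius, Cauchy's estimates bound its first derivative by $2n/\rho_d$ and its second by $16n/\rho_d^2$. Both bounds are $r^{-O(d)}$.

Near $P^{(d)}$ we have $\varphi_d=\varphi_{2d}\circ\Phi_d$. Indeed, by Lemma 11 the matrices $L_d(P)$ and $L_{2d}(\Phi_d(P))$ have the same characteristic polynomial. Both equal $N_d$ at $P=P^{(d)}$, so by continuity their eigenvalues carry the same labels.

Let $\mathcal J_d$ be the derivative of $\Phi_d$ at $P^{(d)}$. The chain rule gives
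$$g_d=\mathcal J_d^T\,\nabla\varphi_{2d}\big(\Phi_d(P^{(d)})\big).$$
The point $\Phi_d(P^{(d)})$ is within $\varepsilon_d<\rho_{2d}/2$ of $P^{(2d)}$. So there is an absolute constant $c$, **independent of $C$**, such that
$$\|\mathcal J_d\|\le r^{-cd},\qquad\|g_d-\mathcal J_d^Tg_{2d}\|_F\le r^{-cd}\varepsilon_d.\tag{12}$$

**The gradient at degree $n$.** The derivative of $\mu_j$ with respect to the coefficient of $z^k$ in $\chi$ is $-\mu_j^k/\chi'(\mu_j)$. Hence
$$g_n=-\sum_j\frac{c_j/\chi'(\mu_j)}{1-\mu_jz}\pmod{z^n}.$$
Evaluate this by the standard fast algorithms:

1. Compute the values $\chi'(\mu_j)$ by a product tree and a remainder tree.
2. Perform the $n$ scalar divisions.
3. Add the fractions along a binary tree.
4. Perform one power series division.

Each polynomial or series division uses Newton iteration for the reciprocal of a product of factors $1-\mu_jz$. The first $n$ coefficients of such a reciprocal are at most $4^n$ in modulus. Also $|\chi'(\mu_j)|\ge r^{n-1}$. So every exact intermediate quantity has norm at most $2^{O(nb)}$.

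The computation has $O(\log^2n)$ layers. Each acts on polynomials with $O(n)$ coefficients in total and amplifies errors by at most $2^{O(nb)}$. Working with $O(nb\log^2n)$ bits therefore gives $\tilde g_n$ within $\varepsilon_n$ of $g_n$. The cost is $n^2b\log^{O(1)}(nb)$.

**Backward pass.** For $d=n/2,\dots,2,1$, use (10) to compute $\tilde g_d$ within $\varepsilon_d$ of $\mathcal J_d^T\tilde g_{2d}$. By (12), the errors $e_d=\|\tilde g_d-g_d\|_F$ satisfy
$$e_d\le r^{-cd}(e_{2d}+2\varepsilon_d),\qquad e_n\le\varepsilon_n.$$
Since $d+2d+\dots+k<2k$, an error made at degree $k$ is amplified by at most $r^{-2ck}$ in total. Take $C=2c+8$. Then
$$e_d\le2\sum_{k=d,2d,\dots,n}r^{(C-2c)k}\le r.$$
In particular $\|\tilde g_d\|_F\le2^{O(db)}$, so Lemma 11(3) applies throughout. We output $-\tilde g_1^T$.

The two passes cost $O(n^\alpha b\log b)$. The scalar computations cost $n^2b\log^{O(1)}(nb)$. $\square$

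## 5. Proofs of the main theorems

We first remove the assumptions on $n$ and $\Xi$.

**Lemma 12.** Let $A$ be $b$-separated of order $k\ge2$, with $\|A\|\le2$, and let $p\ge b$. With probability at least $1-2^{-p}$, the spectral projector for some set of $\lfloor k/2\rfloor$ eigenvalues can be computed to $p$ bits at cost $O(\mathcal T(k,p))$.

*Proof.* Let $n$ be the power of two in $[k,2k)$, and put
$$A^+=\tfrac1{16}\Big(A\oplus\operatorname{diag}(3+j/n)_{j=1}^{n-k}\Big).$$
This matrix is $(b+4)$-separated and has norm at most $1/4$.

Add to each entry an independent uniform sample from the square $[0,\gamma]+i[0,\gamma]$, where $\gamma=2^{-cp}$ and $c$ is large. Apply Lemma 5 to the polynomial (4). With probability at least $1-2^{-p}$, the perturbed matrix is at distance at least $2^{-O(p)}$ from $\Xi$. This remains true of its rounding $M$ to sufficiently many bits, and $O(p)$ bits suffice. In particular, only $O(p)$ random bits per entry are needed.

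Proposition 9 now applies to $M$ with parameter $O(p)$. By Lemma 6, the eigenvalues that come from $A$ are those whose computed modulus is below $5/32$. Set $c_j=1$ for $\lfloor k/2\rfloor$ of them and $c_j=0$ for all other eigenvalues. Return the leading $k\times k$ block of the computed projector. For $c$ large, Lemma 6 bounds the error by $2^{-p}$. $\square$

### Proof of Theorem 2

Put $p_j=c(j+1)b$, with $c$ a large constant. A call at depth $j$ receives a dyadic matrix $A'$ of order $k\le\lceil n2^{-j}\rceil$. We maintain the invariant that $A'$ is $(b+1)$-separated and $\|A'\|\le2$. The call must return the eigenvalues and unit eigenvectors of $A'$ to within $2^{-p_j}$.

The first call receives $A$ rounded to $p_0$ bits. By Lemma 6, its output is accurate enough for the theorem. Calls with $k=1$ are trivial.

*Splitting.* For $k\ge2$, apply Lemma 12 with $p=p_{j+1}$. This approximates a spectral projector and hence its complement. Treat each of the two as follows.

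Let $\Pi$ be the exact projector and $h$ its rank. Draw $\Omega\in\mathbb C^{k\times h}$ with independent entries uniform in the unit square. Let the columns of $W$ be an orthonormal basis of the range of $\Pi^*$. The nonzero singular values of a projector are at least 1, so
$$\sigma_{\min}(\Pi\Omega)\ge\sigma_{\min}(W^*\Omega)\ge\operatorname{dist}\big(\Omega,\{X:\det(W^*X)=0\}\big).$$
By Lemma 5, this is at least $2^{-O(b)}$, except with probability $2^{-3b}$. Also $\|\Pi\Omega\|\le2^{O(b)}$.

Let $Q$ be the orthonormal QR factor of $\Pi\Omega$, and put $A''=Q^*A'Q$. By Lemma 7, we can compute $Q$ and $A''$ with error $2^{O(b)-p_{j+1}}$. Recurse on the computed $A''$, and multiply the returned eigenvectors by the computed $Q$.

*The invariant.* The range of $Q$ is invariant, so $A'Q=QA''$. The eigenvalues of $A''$ are among those of $A'$, and its spectral projectors are the corresponding matrices $Q^*\Pi_i(A')Q$. Passing from $A'$ to the exact $A''$ therefore cannot decrease the gaps, increase the norm, or increase the projector norms.

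By Lemma 6, the computational error changes each of these quantities by at most $2^{-3b}$ when $c$ is large. There are at most $b$ such changes along any branch, including the initial rounding. So the invariant holds.

*Accuracy.* By Lemma 6, the eigenpairs returned by the subcall are within $2^{O(b)-p_{j+1}}$ of eigenpairs of the exact $A''$. The isometry $Q$ maps the latter to eigenpairs of $A'$. The implied constants do not depend on $c$. So for $c$ large, the final error is at most $2^{-p_j}$.

*Probability and cost.* There are fewer than $n$ nontrivial calls. Given success so far, each fails with probability at most $3\cdot2^{-3b}$. The total failure probability is less than $2^{-b}$. The cost is
$$\sum_j2^j\,O\big(\mathcal T(\lceil n2^{-j}\rceil,p_{j+1})\big)\le O(\mathcal T(n,b))\sum_j2^{-j}(j+2)^{O(1)}=O(\mathcal T(n,b)).\qquad\square$$

### Proof of Theorem 1

We regularize as in [2, 3]. Let $\gamma=\delta/12$ and $M=A+\gamma G$, with $G$ as in (F2). Consider three events.

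- We have $\|G\|\le6$, except with probability $2e^{-9n}$. Then $\|M-A\|\le\delta/2$ and $\|M\|\le3/2$.
- We have $\sum_{|\lambda_j|<2}\|\Pi_j\|^2\le16n^3/\gamma^2$, except with probability $1/(4n)$. This follows from (F2) and Markov's inequality.
- The eigenvalues of $M$ are at least $2^{-O(b)}$ apart, except with probability $1/(4n)$. This follows from (3) and Lemma 5, applied to the discriminant.

On these events, $M/2$ has norm at most 1 and is $cb$-separated for every sufficiently large constant $c$. Apply Theorem 2 with parameter $cb$.

This needs $G$ to $O(b)$ bits. We generate it from uniform variables by the Box–Muller formula and (F4), at cost $n^2b\log^{O(1)}b$. The formula is $2^{O(b)}$-Lipschitz as long as no uniform variable lies within $2^{-4b}$ of 0 or 1. Including this exceptional event, the total failure probability is below $3/(4n)$.

Write $M=V_0D_0V_0^{-1}$, where the columns of $V_0$ are the unit eigenvectors being approximated. The $j$th row of $V_0^{-1}$ has norm $\|\Pi_j\|$. Hence
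$$\|V_0\|\|V_0^{-1}\|\le\Big(n\sum_j\|\Pi_j\|^2\Big)^{1/2}\le48n^2/\delta.$$
The computed $V$ and $D$ are within $2^{O(b)-cb}$ of $V_0$ and $D_0$. For $c$ large, this gives $\|VDV^{-1}-M\|\le\delta/2$ and $\|V\|\|V^{-1}\|\le50n^2/\delta$. This proves part 1.

Let $Q_0$ be the unitary QR factor of $V_0$. Then $Q_0^*MQ_0$ is upper triangular. Lemma 7, applied to $V^*V$, yields a matrix $Q$ within $2^{O(b)-cb}$ of $Q_0$. Let $T$ be the upper triangular part of $Q^*MQ$, computed to $cb$ bits. For $c$ large, part 2 follows. $\square$

## 6. Consequences and the converse

**Proof of Corollary 3.** In each case we rescale by a power of two and use Theorem 1 with tolerance $\eta=2^{-cb}$, for a large constant $c$.

*Hermitian matrices.* If $A=A^*$, the computed Schur factor satisfies $\|T-T^*\|=O(\eta)$. Since $T$ is triangular, it is within $O(\sqrt n\,\eta)$ of the real part of its diagonal.

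*Singular value decomposition.* Randomly perturb $A$ by at most $\delta/2$. By Lemma 5 with $f=\det$, we then have $\sigma_{\min}(A)\ge2^{-O(b)}$, except with probability $1/(4n)$. Compute $A^*A\approx V\Sigma^2V^*$ by the Hermitian case, and set $U=AV\Sigma^{-1}$. Both $U^*U-I$ and $A-U\Sigma V^*$ have norm at most $2^{O(b)}\eta$.

*Pencils.* Given $(A_1,A_2)$, perturb $A_2$ in the same way. Using Lemma 7 and Theorem 1, compute a Schur form $A_2^{-1}A_1\approx UTU^*$ and a QR factorization $A_2U\approx QR$. Then $Q^*A_2U$ and $Q^*A_1U$ are within $2^{O(b)}\eta$ of the triangular matrices $R$ and $RT$. $\square$

**Proof of Proposition 4.** Divide the two integer matrices by $2^{2b}$, obtaining $X$ and $Y$ of norm at most 1. The entries of $XY$ are multiples of $2^{-4b}$. Put $\Delta=2^{-6b}\operatorname{diag}(1,\dots,n)$ and
$$A=\begin{pmatrix}\Delta&X&0\\0&I+\Delta&Y\\0&0&2I+\Delta\end{pmatrix}.$$
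Its eigenvalues are at least $2^{-6b}$ apart. It has a block unit upper triangular eigenvector matrix whose blocks have norm $O(\sqrt n)$. So $A/4$ is $O(b)$-separated and has norm at most 1.

For $\lambda=2+\Delta_{jj}$, take the eigenvector whose last block is the coordinate vector $e_j$. Its first block is
$$(\lambda-\Delta)^{-1}X(\lambda-1-\Delta)^{-1}Ye_j,$$
which is within $2^{-5b}$ of $\frac12XYe_j$.

Suppose $\|A/4-VDV^{-1}\|\le2^{-cb}$, with $c$ large. The columns of $V$ are exact eigenvectors of $VDV^{-1}$. By Lemma 6, the entries of $D$ identify the relevant columns, and rescaling them gives the eigenvectors above to within $2^{-6b}$. Rounding then recovers $XY$ exactly. The rescaling takes $O(n^2)$ divisions at precision $O(b)$. $\square$
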